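\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\mathfrak{d}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\NL}{\mathcal{N}}
\newcommand{\Lin}{\mathcal{L}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\yb}{\bar y}
\newcommand{\tA}{\tilde A}
\newcommand{\tB}{\tilde B}
\newcommand{\avg}[1]{\langle #1\rangle}

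\title[The inviscid limit at multidimensional shock formation]{The inviscid limit of compressible Navier--Stokes\\ at multidimensional shock formation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the vanishing viscosity limit for symmetric hyperbolic--parabolic systems, such as the compressible Navier--Stokes--Fourier equations, in any number of space dimensions. We suppose that the inviscid solution forms a shock, possibly degenerate, while remaining smooth in coordinates adapted to the front. We show that the viscous solution with the same data exists through the time of formation, and we approximate it to arbitrary order. The leading term is given by one explicit Laplace integral, so no matching is needed. When the inviscid solution forms a cusp of exponent $1/(2n+1)$, the sharp rate of convergence in $L^\infty$ is $\nu^{1/(2n+2)}$. In particular, the rate at nondegenerate formation is $\nu^{1/4}$ in every dimension.
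\end{abstract}

\maketitle

\section{Introduction}

We consider systems of the form
\begin{equation}\label{eq:main}
S(u)\p_t u+A_j(u)\p_j u=\nu B_{jk}(u)\p_j\p_k u+\nu Q(u,\nabla u)
\end{equation}
in $d\ge1$ space dimensions, with repeated indices summed from $1$ to $d$. The main example is the compressible Navier--Stokes--Fourier system, which reduces to the Euler equations at $\nu=0$. Let $u^\nu$ and $u^0$ be the viscous and inviscid solutions with the same smooth data. Compressive waves steepen, and $\nabla u^0$ can blow up in finite time. We describe $u^\nu$ for small $\nu$ up to this time and slightly past it, without any symmetry assumption.

\subsection{Background}
Our starting point is the work of Chaturvedi and Graham \cite{CG} on the one-dimensional Burgers equation. They matched an outer and an inner expansion to approximate $u^\nu$ to arbitrary order until $u^0$ forms a nondegenerate shock, and deduced that $\|u^\nu-u^0\|_{L^\infty}\asymp\nu^{1/4}$. They proposed three extensions: to the development of the shock, to systems in one dimension, and to compressible fluids in several dimensions.

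The first two have since been taken up. Wang, Yang, and Zhang \cite{WYZ} follow the Burgers solution for a fixed time after formation. Anderson, Chaturvedi, and Graham \cite{ACG2} treat one-dimensional systems with physical viscosity, up to the time of nondegenerate formation. To our knowledge, the third problem has remained open, as has degenerate formation for systems even in one dimension. We address both.

\subsection{Setup}
Write $x=(x_1,x')\in\Omega=\R\times\Omega'$, where $\Omega'$ is $\R^{d-1}$ or $\mathbb{T}^{d-1}$. The unknown $u=(u^{\mathrm I},u^{\II})$ takes values in an open set $\mathcal V\subset\R^N$, on which the coefficients are smooth. The inviscid block $u^{\mathrm I}$ may be absent. We assume the usual normal form \cite{Kaw}:
\begin{enumerate}[label=(H\arabic*),series=hyp,leftmargin=3.5em,itemsep=3pt]
\item\label{H1} $S=\operatorname{diag}(S^{\mathrm I},S^{\II})$ is symmetric and positive definite, and each $A_j$ is symmetric.
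\item\label{H2} $B_{jk}=\operatorname{diag}(0,b_{jk})$, where $b_{jk}^\top=b_{kj}$ and $b_{jk}\zeta_k\cdot\zeta_j>0$ unless $\zeta_1=\dots=\zeta_d=0$. Also, $Q=(0,Q^{\II})$ is a quadratic form in $\nabla u$.
\end{enumerate}
For Navier--Stokes--Fourier, $u^{\mathrm I}$ is the density and $u^{\II}$ consists of the velocity and temperature. The hypotheses hold away from vacuum for a thermodynamically stable gas with positive shear viscosity and heat conductivity and nonnegative bulk viscosity (positive total viscosity if $d=1$).

We start at a time $t_0<0$ and let the shock form at $t=0$. We assume that the singularity of $u^0$ comes from a degenerating change of variables.
\begin{enumerate}[resume*=hyp]
\item\label{H3} There are smooth functions $X$ and $U$ of $(t,y,x')\in[t_0,0]\times\Omega$ such that
\[
u^0\big(t,X(t,y,x'),x'\big)=U(t,y,x')\in\mathcal V,
\]
and $J:=\p_yX$ is positive for $t<0$. Outside a compact set, $J=1$ and $U$ equals a constant $\bar u$. The function $X(t,0,x')$ is bounded with all its derivatives.
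\item\label{H4} The function $J_*:=J|_{t=0}$ vanishes somewhere. For some integer $n\ge1$,
\[
J_*\gtrsim\min\{|y|,1\}^{2n}\qquad\text{and}\qquad|\p_y^i\p_{x'}^\gamma J_*|\lesssim J_*^{\,1-\frac i{2n}-\frac{|\gamma|}2}
\]
whenever the last exponent is positive.
\item\label{H5} On the singular set $\Sing:=\{t=0,\ J=0\}$, we have $\p_tJ<0$ and $\p_yU^{\II}\ne0$, and the matrix $A_1-(\p_tX)S-\sum_{j\ge2}(\p_jX)A_j$ has rank $N-1$.
\end{enumerate}
Nondegenerate formation is the case $n=1$. Then the second bound in \ref{H4} is automatic, because $J_*\ge0$ implies $|\nabla J_*|^2\lesssim J_*$. When $d=1$, \ref{H4} says only that $J_*$ has a single zero, of finite order $2n$. Hypothesis \ref{H5} says that the shock forms in a simple, genuinely nonlinear characteristic on which the viscosity acts. This is the situation for sound waves in an ideal gas. The characteristic need not be the fastest one, and $\Sing$ need not be a point.

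The setting of \cite{CG} is the case $N=d=n=1$, with $X=y+(t-t_0)\mathring u(y)$ and $U=\mathring u(y)$. For scalar laws in any dimension, the smoothness in \ref{H3} comes from the method of characteristics. For one-dimensional systems, it is proved for open sets of data in \cite{ACG1}. In Appendix~\ref{sec:examples}, we construct solutions of general systems, including Euler, that satisfy \ref{H3}--\ref{H5} and blow up at a single point, for every $d$ and $n$.

We now define the leading approximation. Set
\[
\rho:=\nu^{1/(2n+2)},\qquad I:=[t_0,\Lambda\rho^{2n}],
\]
where $\Lambda\ge0$ is arbitrary but fixed. Extend $X$ and $U$ smoothly to small $t>0$, keeping the behavior at infinity in \ref{H3}. The set $\Sing$ lies in $\{t=y=0\}$, and we identify it with a compact subset of $\Omega'$. For $x'$ near $\Sing$, evaluate the following at $(0,0,x')$:
\begin{equation}\label{eq:constants}
e:=\p_yU,\qquad a:=-\p_tJ,\qquad\beta:=\frac{\mathbf n_j\mathbf n_k\,B_{jk}e\cdot e}{Se\cdot e},\qquad\kappa:=\frac a{2\beta},
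\end{equation}
where $\mathbf n=(1,-\nabla_{x'}X)$. By \ref{H2} and \ref{H5}, $a$ and $\beta$ are positive. Extend $\kappa$ to a smooth positive function on $\Omega'$ that is constant outside a compact set. Let $\avg{\,\cdot\,}$ be the average in $y\in\R$ against the probability density proportional to $\exp(-\Phi/\nu)$, where
\begin{equation}\label{eq:phase}
\Phi(t,x;y):=\kappa(x')\int_0^y\big[X(t,y',x')-x_1\big]\,dy'.
\end{equation}
Our leading approximation is
\[
\hat u(t,x):=U(t,\yb,x'),\qquad\yb(t,x):=\avg y.
\]
For $t\le0$, the minimizer of $\Phi$ is the label $y$ that gives $u^0(t,x)$. So $\hat u$ replaces this label by an average, as Hopf's formula \cite{Hopf} does for Burgers.

\subsection{Results}
In the following, $u^\nu(t_0,\cdot)=u^0(t_0,\cdot)$. Theorem~\ref{thm:main} gives a more precise statement that includes derivatives.

\begin{theorem}\label{thm:rough}
Assume \ref{H1}--\ref{H5}, and fix $\Lambda\ge0$ and $\eps>0$. For small $\nu$, the solution $u^\nu$ exists classically on $I\times\Omega$, and
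\[
\|u^\nu-\hat u\|_{L^\infty(I\times\Omega)}\le C\rho^{3/2-\eps}.
\]
Moreover, for each $K\ge0$ there is an approximate solution $u_{[K]}$, obtained from an explicit function by solving $K$ linear equations, such that for small $\nu$,
\[
\|u^\nu-u_{[K]}\|_{L^\infty(I\times\Omega)}\le C_K\rho^{(K+3)/2-\eps}.
\]
\end{theorem}

The first estimate already determines the rate of the inviscid limit and the shape of $u^\nu$ near the singularity.

\begin{corollary}\label{cor:rate}
Assume \ref{H1}--\ref{H5}. There is $C\ge1$ such that for small $\nu$,
\[
C^{-1}\nu^{1/(2n+2)}\le\|u^\nu-u^0\|_{L^\infty([t_0,0]\times\Omega)}\le C\nu^{1/(2n+2)}.
\]
\end{corollary}

\begin{corollary}\label{cor:profile}
Assume \ref{H1}--\ref{H5}. Fix $x'\in\Sing$ and let $b:=\p_y^{2n}J_*(0,x')/(2n)!$, which is positive. Put $t=\rho^{2n}\tau$ and $x_1=X(t,0,x')+\rho^{2n+1}\xi$. As $\nu\to0$,
\[
\rho^{-1}\big[u^\nu(t,x)-U(0,0,x')\big]\to\mathcal U(\tau,\xi)\,e
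\]
locally uniformly in $(\tau,\xi)\in\R^2$, where
\[
\mathcal U:=\kappa^{-1}\p_\xi\log\int_\R\exp\Big[\kappa\Big(\xi\eta+\frac{a\tau\eta^2}2-\frac{b\eta^{2n+2}}{(2n+1)(2n+2)}\Big)\Big]d\eta.
\]
\end{corollary}

By Cole--Hopf, $\mathcal U$ solves the viscous Burgers equation $\mathcal U_\tau-a\,\mathcal U\mathcal U_\xi=\beta\,\mathcal U_{\xi\xi}$. Since $\tau>0$ is allowed, Corollary~\ref{cor:profile} also covers the first stage of shock development.

\begin{remark}
We do not claim that the exponent $(K+3)/2$ is optimal. Also, our correctors depend on $\nu$, so they are less explicit than the terms of the expansions in \cite{CG,ACG2}.
\end{remark}

\subsection{Related works}
The profile $\mathcal U$ is not new. For $n=1$ it appears in Il'in's analysis of convex scalar laws in one dimension \cite{Ilin}, in \cite{CG,ACG2}, and in the local limit theorem of Bressan, Caravenna, and Shen \cite{BCS}. Zakharov \cite{Zak} found the profiles with $n\ge2$ for scalar laws in one dimension.

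Fully developed shocks were treated by Goodman and Xin \cite{GX} in one dimension and by Gu\`es, M\'etivier, Williams, and Zumbrun \cite{GMWZ} in several. Like these works and \cite{CG}, we finish by building an approximate solution accurate enough to survive a lossy energy estimate.

The picture in \ref{H3} comes from the theory of inviscid shock formation; see Alinhac \cite{Ali}, Christodoulou \cite{Chr}, Luk and Speck \cite{LS}, Abbrescia and Speck \cite{AS}, and Shkoller and Vicol \cite{SV}. Our passage from a lossy estimate for all derivatives to a sharp one is in the spirit of Christodoulou's descent scheme. The weight we use on the nonshocking components is a variant of Goodman's \cite{Good}.

\subsection{Future directions}
One would like to describe Navier--Stokes for an open set of data and for a time after formation that is independent of $\nu$. We fall short of this in two ways. First, we reach only times of order $\nu^{n/(n+1)}$ past formation. Fixed times are known for scalar laws in one dimension \cite{Ilin,WYZ}, and we do not recover those results. Second, for multidimensional systems, \ref{H3} is a hypothesis on the inviscid solution. The stability theorems for Euler cited above give this structure on open sets of data, but with limited regularity. We have not shown that they supply as many derivatives as we use.

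\subsection{Organization}
Section~\ref{sec:overview} sets up coordinates and outlines the proof. Section~\ref{sec:leading} studies the leading approximation, and Section~\ref{sec:linear} the equation linearized about it. We prove the main results in Section~\ref{sec:approx}. Appendix~\ref{sec:examples} contains examples.

\section{Proof overview}\label{sec:overview}

\subsection{Notation}
Constants may depend on the system, on $X$, $U$, and $\Lambda$, on orders of differentiation, and on small exponents $\eps$. They never depend on $\nu$, which is always small. Subscripts $t$, $y$, and $j$ on $X$, $U$, $J$, $\Phi$, and $\yb$ denote derivatives. A multi-index $\alpha=(\alpha_0,\alpha_1,\alpha')$ refers to $(t,x_1,x')$, or to $(t,y,x')$ for functions of the label. The unit multi-indices are $\iota_0,\dots,\iota_d$. A tilde on a coefficient denotes left multiplication by $S^{-1}$. For a vector $Z$, $\p_Z$ is the derivative in the state $u$ in the direction $Z$.

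\subsection{Inviscid structure}
We flatten the front by replacing $x_1$ with $x_1-X(t,0,x')$. Thus from now on
\[
X(t,0,x')=0.
\]
The coefficients acquire a dependence on $(t,x')$ with bounded derivatives, and they keep the structure in \ref{H1} and \ref{H2}, except that $Q$ gains a term linear in $\nabla u$. We call the new lower-order term $F$; its rows in block $\mathrm I$ still vanish. The equation becomes
\[
\NL(u):=\p_tu+\tA_j\p_ju-\nu\tB_{jk}\p_j\p_ku-\nu\tilde F(u,\nabla u)=0.
\]
At $y=0$, the matrix in \ref{H5} is now $A_1$, and $\beta=B_{11}e\cdot e/(Se\cdot e)$.

In the variables $(t,y,x')$, the inviscid equation reads
\begin{equation}\label{eq:hodo}
A_1U_y=X_tSU_y+\sum_{j\ge2}X_jA_jU_y-JH,\qquad H:=SU_t+\sum_{j\ge2}A_jU_j.
\end{equation}
For $t>0$, this holds up to a smooth error that vanishes to infinite order at $t=0$. On $I$, that error and its derivatives are smaller than any power of $\nu$.

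On $\Sing$, we have $X_t=X_j=0$. Also $J=J_y=J_j=0$, because $J_*$ is minimal there. Thus \eqref{eq:hodo} gives $A_1e=0$. Differentiating \eqref{eq:hodo} in $y$, pairing with $e$, and using \ref{H5}, we obtain
\begin{equation}\label{eq:GNL}
\ker A_1=\R e\qquad\text{and}\qquad e\cdot(\p_eA_1)e=-a\,Se\cdot e\qquad\text{on }\Sing.
\end{equation}

We measure the distance to $\Sing$ by
\[
\dist(t,y,x'):=\big(|t|+J_*(y,x')+\rho^{2n}\big)^{1/(2n)}.
\]

\begin{lemma}\label{lem:inviscid}
The following hold on $I\times\Omega$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\dist$ is Lipschitz in $y$, $\min\{|y|,1\}\lesssim\dist\lesssim1$, and $J\ge c\,\dist^{2n}-C\rho^{2n}$.
\item If $|\gamma|\ge1$ and $k=2n+1-2n\gamma_0-\gamma_1-n|\gamma'|$, then $|\p^\gamma X|\lesssim\dist^{\max\{k,0\}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two claims in (i) follow from \ref{H4}. For $t\le0$ we have $J\gtrsim J_*+|t|$, by $J_t<0$ near $\Sing$ and by positivity elsewhere. For $t>0$ we have $J\ge J_*-Ct$. This proves (i). If $\gamma_1\ge1$, then $\p^\gamma X$ is a derivative of $J$, and (ii) follows from \ref{H4} and $|t|\le\dist^{2n}$. If $\gamma_1=0$, we integrate the bound for $\p^\gamma J$ from $0$ to $y$. The integrand has compact support, and on this interval $\dist\lesssim\dist(t,y,x')$ by (i). So we gain a factor $\min\{|y|,1\}\lesssim\dist$.
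\end{proof}

\subsection{An approximate solution}
At distance $\dist$ from $\Sing$, the solution varies by $\dist$ over the scales $\dist^{2n}$ in $t$, $\dist^{2n+1}$ in $x_1$, and $\dist^n$ in $x'$. The viscous term then has size $\nu\dist^{-4n-1}$. We first adjust $\hat u$ to a function $w$ whose residual $\NL(w)$ is smaller than this by a factor of $\dist$.

The main step is to invert the linearized operator $\Lin=\NL'(w)$. Before the viscous time scale, the $L^2$ norm of a solution can grow like $|t|^{-1/2}$. In one dimension, this growth is mild enough to let us improve $w$ by iteration. In several dimensions it is not, because passing from $L^2$ to $L^\infty$ also costs the small transverse scale.

We therefore use two estimates. The first controls all suitably scaled derivatives in $L^2(\Omega)$. It loses a large power of $|t|$, but the power does not depend on the number of derivatives. The second is an estimate on each line $\{x'=\text{const}\}$, with the growth rate $1/2+\eps$. It treats transverse terms as forcing. These terms lose derivatives but gain a power of $|t|$. Interpolation with the first estimate recovers the derivatives, and after finitely many rounds the loss is gone.

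Each application of $\Lin^{-1}$ then reduces the residual by a factor of $\rho^{1/2}$. Once the residual is small enough, a standard energy estimate completes the proof.

\section{The leading approximation}\label{sec:leading}

For each $(t,x)\in I\times\Omega$, choose a minimizer $y_0$ of $\Phi(t,x;\cdot)$ and set
\[
\delta(t,x):=\dist(t,y_0,x').
\]
Since $x_1=X(t,y_0,x')$, Lemma~\ref{lem:inviscid} gives
\begin{equation}\label{eq:delta-x}
\delta\gtrsim\min\{|x_1|,1\}^{1/(2n+1)}.
\end{equation}

\begin{definition}
A $\nu$-dependent function $g$ on $I\times\Omega$ belongs to $\Sigma^k$ if, for every $\alpha$,
\[
|\p^\alpha g|\lesssim\delta^{\,k-2n\alpha_0-(2n+1)\alpha_1-n|\alpha'|}.
\]
\end{definition}

Because $\rho\le\delta\lesssim1$, we have $\Sigma^k\Sigma^l\subset\Sigma^{k+l}$, $\Sigma^{k+1}\subset\Sigma^k$, and $\nu\Sigma^k\subset\Sigma^{k+2n+2}$.

\subsection{The averaged label}
Let $m:=\p_1\yb$.

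\begin{lemma}\label{lem:Laplace}
We have the following.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $|\yb-y_0|\lesssim\nu\delta^{-2n-1}$, $\yb_t\in\Sigma^{1-2n}$, $m\in\Sigma^{-2n}$, and $\yb_j\in\Sigma^{1-n}$ for $j\ge2$.
\item $X(t,\yb,x')-x_1\in\nu\Sigma^{-1}$.
\item If $h$ is bounded with all its derivatives, then $\avg{(y-\yb)^4h(t,x',y,\yb)}\in\nu^2\Sigma^{-4n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $(t,x)$, freeze the values $y_0$ and $\delta$, and put $s:=(\rho/\delta)^{n+1}\le1$. For $p$ near $0$ in $\R^{d+1}$, define
\[
\psi(p,\eta):=\delta^{-2n-1}\Phi_y\big(t+\delta^{2n}p_0,\ x_1+\delta^{2n+1}p_1,\ x'+\delta^np';\ y_0+\delta\eta\big).
\]
At the displaced point, the density of $\eta=(y-y_0)/\delta$ is proportional to $\exp(-s^{-2}\int\psi\,d\eta)$. All the claims concern derivatives in $p$ at $p=0$.

We have $\psi(0,0)=0$ and $\dist(t,y_0+\delta\eta,x')\lesssim\delta(1+|\eta|)$. So by Lemma~\ref{lem:inviscid}(ii), $\psi$ and each of its derivatives are $O((1+|\eta|)^{2n+1})$ at $p=0$. Moreover, $\p_\eta\psi(0,\eta)=\kappa\delta^{-2n}J$. Lemma~\ref{lem:inviscid}(i) gives three lower bounds for this quantity:
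\begin{itemize}
\item it is at least $-C(\rho/\delta)^{2n}$ everywhere;
\item it is at least $c-C(\rho/\delta)^{2n}$ for $|\eta|\le c$;
\item it is at least $c$ where $|y|\ge C\delta$, hence outside an $\eta$-interval of bounded length.
\end{itemize}

Suppose first that $\delta\ge L\rho$ for a large constant $L$. Then $\eta\psi(0,\eta)\ge c\eta^2$. By the implicit function theorem, $\psi(p,\cdot)$ has a zero $\eta_c(p)$ with $\eta_c(0)=0$ and bounded derivatives at $p=0$. In the variable $\zeta=(\eta-\eta_c)/s$, the density is proportional to $\exp(-\Theta)$, where
\[
\Theta(p,s,\zeta):=\zeta^2\int_0^1(1-\theta)\,\p_\eta\psi(p,\eta_c+\theta s\zeta)\,d\theta.
\]
Regard $s\in[0,1]$ as a free parameter. At $p=0$, we have $\Theta\ge c\zeta^2$, and $\Theta$ and its derivatives in $(p,s)$ grow at most polynomially in $\zeta$. Hence the average of any function whose derivatives grow polynomially has bounded derivatives in $(p,s)$ at $p=0$. Since $\Theta(p,0,\cdot)$ is even, $\avg\zeta$ and its $p$-derivatives are $O(s)$. Therefore
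\begin{equation}\label{eq:mean}
\avg\eta-\eta_c=O(s^2)\qquad\text{and}\qquad\psi(p,\avg\eta)=O(s^2),
\end{equation}
together with all $p$-derivatives at $p=0$.

If instead $\delta<L\rho$, then $s\asymp1$ and $\eta\psi(0,\eta)\ge c\eta^2-C$. We take $\eta_c=0$ and differentiate under the integral. Averages again have bounded derivatives, and \eqref{eq:mean} holds trivially.

Now $s^2=\nu\delta^{-2n-2}$, so \eqref{eq:mean} gives (i) and (ii). For (iii), write $y-\yb=\delta s(\zeta-\avg\zeta)$ and note that $(\delta s)^4=\nu^2\delta^{-4n}$.
\end{proof}

By (i), $\dist(t,\yb,x')\lesssim\delta$. It follows from the chain rule that a function of $(t,y,x')$ that is bounded with all its derivatives lies in $\Sigma^0$ when evaluated at $y=\yb$. If the function is also $O(\dist)$, then it lies in $\Sigma^1$.

\begin{lemma}\label{lem:scalar}
With the derivatives of $X$ evaluated at $y=\yb$, the functions
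\[
\yb_t+X_tm+\nu\frac{J_t}{2\kappa}\p_1m,\qquad1-Jm,\qquad\text{and}\qquad\yb_j+X_jm\quad(j\ge2)
\]
belong to $\nu\Sigma^{-4n}$. Moreover $m>0$, and for $t<0$,
\begin{equation}\label{eq:slope}
m(t,x)\le\big[\inf_yJ(t,y,x')\big]^{-1}.
\end{equation}
\end{lemma}

\begin{proof}
Differentiating the average, we find
\[
m=\frac\kappa\nu\avg{(y-\yb)^2},\qquad\p_1m=\frac{\kappa^2}{\nu^2}\avg{(y-\yb)^3},\qquad\yb_t=-\frac\kappa\nu\Big\langle(y-\yb)\int_{\yb}^yX_t\,dy'\Big\rangle.
\]
By Taylor's theorem, the last integral is $X_t(y-\yb)+\frac12J_t(y-\yb)^2+(y-\yb)^3h$, with $h$ as in Lemma~\ref{lem:Laplace}(iii). This proves the first claim.

Differentiating Lemma~\ref{lem:Laplace}(ii) gives $Jm-1\in\nu\Sigma^{-2n-2}$ and $X_j+J\yb_j\in\nu\Sigma^{-n-1}$. Thus
\[
\yb_j+X_jm=m(X_j+J\yb_j)-\yb_j(Jm-1)\in\nu\Sigma^{-3n-1}.
\]
Both $2n+2$ and $3n+1$ are at most $4n$, so the next two claims follow.

Finally, integration by parts gives $\nu=\avg{(y-\yb)(\Phi_y(y)-\Phi_y(\yb))}$. The right side is at least $\kappa\avg{(y-\yb)^2}\inf_yJ$, which proves \eqref{eq:slope}.
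\end{proof}

\subsection{The residual}
The viscosity also forces the nonshocking components. We cancel the leading part of this forcing by an explicit term.

\begin{proposition}\label{prop:w}
There is an explicit function $w$, equal to $\bar u$ outside a fixed compact set, such that
\[
w(t_0,\cdot)=u^0(t_0,\cdot),\qquad w-\hat u\in\nu\Sigma^{-2n},\qquad\text{and}\qquad\NL(w)\in\nu\Sigma^{-4n}.
\]
\end{proposition}

\begin{proof}
We write $\equiv$ for equality modulo $\nu\Sigma^{-4n}$. By \eqref{eq:hodo} and Lemma~\ref{lem:scalar},
\begin{align*}
S\p_t\hat u+A_j\p_j\hat u&\equiv(1-Jm)H+(\yb_t+X_tm)SU_y+\sum_{j\ge2}(\yb_j+X_jm)A_jU_y\\
&\equiv-\nu\frac{J_t}{2\kappa}(\p_1m)SU_y.
\end{align*}
By Lemma~\ref{lem:Laplace}(i), $\nu B_{jk}\p_j\p_k\hat u\equiv\nu(\p_1m)B_{11}U_y$ and $\nu F(\hat u,\nabla\hat u)\equiv0$. Hence
\begin{equation}\label{eq:res-hat}
S\NL(\hat u)\equiv-\nu(\p_1m)f,\qquad f:=\Big(B_{11}+\frac{J_t}{2\kappa}S\Big)U_y.
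\end{equation}

Consider the points $(0,0,x')$ with $x'$ near $\Sing$. There $f=(B_{11}-\beta S)e$, so $f\cdot e=0$ by the choice of $\beta$. By \eqref{eq:GNL}, we may define $V_0(x'):=(A_1+ee^\top)^{-1}f$. Then $A_1V_0-f=-(e\cdot V_0)e$. Pairing with $e$ and using $A_1e=-J_*H$, we see that $e\cdot V_0=O(J_*)$. Let $V(y,x')$ be the product of $V_0$ and a smooth compactly supported cutoff that equals $1$ near $\Sing$. As a function of $(t,y,x')$, $A_1V-f$ is then $O(\dist)$. So it lies in $\Sigma^1$ at $y=\yb$.

At $t=t_0$ we have $\delta\asymp1$. By Lemma~\ref{lem:Laplace}(ii), the function
\[
g(x):=\nu^{-1}\big[u^0-\hat u-\nu mV(\yb,x')\big]_{t=t_0}
\]
is bounded with all its derivatives, and it is supported in a fixed compact set. Define
\[
w:=\hat u+q,\qquad q:=\nu mV(\yb,x')+\nu g\in\nu\Sigma^{-2n}\subset\Sigma^2.
\]
Only the bound on $\NL(w)$ remains. The terms $\p_tq$, $\p_jq$ with $j\ge2$, and $\nu\nabla^2q$ lie in $\nu\Sigma^{-4n}$. So do $\nu\tilde F(w,\nabla w)$ and the terms of the form $q\nabla w$ and $\nu q\nabla^2w$ that come from changing the coefficients. Also $\p_1q\equiv\nu(\p_1m)V$. By \eqref{eq:res-hat},
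\[
S(\hat u)\NL(w)\equiv\nu(\p_1m)(A_1V-f)\in\nu\Sigma^{-4n-1}\Sigma^1.\qedhere
\]
\end{proof}

\section{The linearized equation}\label{sec:linear}

We now use scales that depend only on time:
\[
W:=\rho^{2n}+\max\{-t,0\},\qquad r:=W^{\frac1{2n}},\qquad\ell:=rW,\qquad\sigma:=W^{\frac1{4n}},\qquad\omega:=\frac\sigma W+\frac{\rho^{2n}}{W^2}.
\]
We have $r\le\delta$, $\nu\le r\ell$, and $\omega\lesssim W^{-1}$. Each of
\begin{equation}\label{eq:small}
\frac rW,\qquad W^{-3/4},\qquad\frac\nu{W^2},\qquad\frac\nu{\ell W}
\end{equation}
is $O(\sigma/W)$. Also $\int_I\omega\,dt\lesssim1$, and $W^{-1}\le\omega$ for $t\ge0$. Hence Gr\"onwall's inequality takes the following form: if $E\ge0$ and $p>b\ge0$, then
\begin{equation}\label{eq:Gronwall}
E'\le\Big(\frac bW+C\omega\Big)E+CW^{-p-1}\quad\text{and}\quad E(t_0)\lesssim1\qquad\Longrightarrow\qquad E\lesssim W^{-p}.
\end{equation}

Define the scaled derivatives and norms
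\begin{gather*}
D^\alpha:=\ell^{\alpha_0+\alpha_1}W^{3|\alpha'|/4}\,\p^\alpha,\\
\|z\|_k(t):=\sum_{|\alpha|\le k}\|D^\alpha z\|_{L^2(\Omega)},\qquad[z]_k(t):=\sum_{|\alpha|\le k}\sup_{x'}\|D^\alpha z\|_{L^2(dx_1)}.
\end{gather*}
These include time derivatives. We also write $|D^{\le k}z|$ for $\sum_{|\alpha|\le k}|D^\alpha z|$.

The linearization of $\NL$ at $w$ has the form
\[
\Lin=\p_t+\tA_j\p_j+\CC-\nu\tB_{jk}\p_j\p_k-\nu\PP_j\p_j,
\]
where the rows of $\PP_j$ in block $\mathrm I$ vanish. By Lemma~\ref{lem:Laplace} and Proposition~\ref{prop:w},
\begin{equation}\label{eq:w-derivs}
\p_tw\in\Sigma^{1-2n},\qquad\p_1w-mU_y\in\Sigma^{1-2n},\qquad\p_jw\in\Sigma^{1-n}\quad(j\ge2).
\end{equation}
Let $\Gamma$ be $w$ or any smooth function of $(t,x',w)$ among the coefficients, such as $S$, $\tA_j$, or $\tB_{jk}$. Since $\delta\ge r$, \eqref{eq:w-derivs} implies
\begin{equation}\label{eq:coeffs}
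|D^\gamma\Gamma|\lesssim r^{1+\gamma_0}W^{|\gamma'|/4}\quad(|\gamma|\ge1),\qquad|D^\gamma\CC|+|D^\gamma\PP_j|\lesssim W^{-1}\quad(|\gamma|\ge0).
\end{equation}
In particular, $\p_1\Gamma=O(1/W)$, while the other first derivatives of $\Gamma$ are $O(r/W)$.

Throughout this section, $z$ solves
\begin{equation}\label{eq:linear}
\Lin z=G,\qquad z(t_0,\cdot)=0,
\end{equation}
where $G$ and all its derivatives are continuous in time with values in $L^2(\Omega)$. For fixed $\nu$, this problem has a unique solution of the same regularity \cite{Kaw}.

\subsection{Inverting the linearized operator}
We first state the two estimates described in Section~\ref{sec:overview} and combine them.

\begin{lemma}\label{lem:coarse}
There is $N_0\ge0$ with the following property. If $p>N_0$ and $\|G\|_k\lesssim W^{-p-1}$ for every $k$, then $\|z\|_k\lesssim W^{-p}$ for every $k$.
\end{lemma}

\begin{lemma}\label{lem:line}
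Let $p\ge\frac12$. Suppose that $[G]_0\lesssim W^{-3/2-\eps}$ and $[z]_2\lesssim W^{-p-\eps}$ for every $\eps>0$. Then $[z]_0\lesssim W^{-p'-\eps}$ for every $\eps>0$, where $p':=\max\{\frac12,p-\frac1{4n}\}$.
\end{lemma}

\begin{definition}
A $\nu$-dependent function $z$ belongs to $\XX^p$ if, for every $k\ge0$ and $\eps>0$,
\[
[z]_k\lesssim W^{-p-\eps}\qquad\text{and}\qquad\|z\|_k\lesssim W^{-p-N_0-\eps}.
\]
\end{definition}

\begin{proposition}\label{prop:linear}
If $G\in\XX^{3/2}$, then the solution of \eqref{eq:linear} belongs to $\XX^{1/2}$.
\end{proposition}

\begin{proof}
Lemma~\ref{lem:coarse} gives the required bound on $\|z\|_k$. By the Sobolev inequality in $x'$, we have $[z]_k\lesssim W^{-3(d-1)/8}\|z\|_{k+d}$. So there is $p\ge\frac12$ such that
\begin{equation}\label{eq:round}
[z]_k\lesssim W^{-p-\eps}\qquad\text{for all }k\text{ and }\eps.
\end{equation}
By Lemma~\ref{lem:line}, we can replace $p$ by $p'$ when $k=0$.

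To recover the derivatives, note that $[\,\cdot\,]_0$ is invariant under spatial translation. Apply the interpolation inequality for Banach-valued functions to the translates of $z$, on a cube of side $h\le c$ in the scaled variables. For $j<k$, this gives
\[
[z]_j(t)\lesssim h^{-j}\sup\,[z]_0+h^{k-j}\sup\,[z]_k.
\]
The suprema run over times in $I$ within $c\ell(t)$ of $t$, where $W$ is comparable to $W(t)$. Taking $h=cW^\eps$ and then $k$ large, we obtain \eqref{eq:round} with $p'$ in place of $p$. After finitely many repetitions, we reach $p=\frac12$.
\end{proof}

\subsection{The growth rate}
The terms of size $1/W$ in the energy identity for $\p_1^iz$ make up the quadratic form
\[
\qq_i(Z):=\tfrac12Z\cdot(\p_1A_1)Z-SZ\cdot\CC Z-i\,SZ\cdot(\p_1\tA_1)Z.
\]
We need its precise size only on the shocking component.

\begin{lemma}\label{lem:form}
For each $i\ge0$ and $\eps>0$, there is $C_*>0$ such that
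\[
\qq_i(Z)\le\Big(\frac{i+\frac12+\eps}W+C\omega\Big)SZ\cdot Z+C_*m\,S\tA_1Z\cdot\tA_1Z.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:w-derivs} and $\nu\le\delta^{2n+2}$, we have $\CC Z=m(\p_Z\tA_1)U_y+O(r/W)|Z|$. Since $w-\hat u=O(\delta^2)$ and $m\delta\lesssim r/W$, we may evaluate all coefficients at $\hat u$ at the cost of $O(\omega)|Z|^2$. Thus $\qq_i=m\mathfrak p_i+O(\omega)|Z|^2$, where
\[
\mathfrak p_i(Z):=\tfrac12Z\cdot(\p_{U_y}A_1)Z-SZ\cdot(\p_Z\tA_1)U_y-i\,SZ\cdot(\p_{U_y}\tA_1)Z.
\]
This form is a continuous function of $(t,y,x')$, evaluated at $y=\yb$.

On $\Sing$, \eqref{eq:GNL} gives $Se\cdot(\p_e\tA_1)e=e\cdot(\p_eA_1)e=-a\,Se\cdot e$. Therefore
\[
\mathfrak p_i(e)=\big(i+\tfrac12\big)a\,Se\cdot e.
\]
The form $S\tA_1Z\cdot\tA_1Z$ is nonnegative and vanishes only on $\R e$. By compactness, there is $C_*$ such that
\[
\mathfrak p_i(Z)<\big(i+\tfrac12+\eps\big)a\,SZ\cdot Z+C_*S\tA_1Z\cdot\tA_1Z\qquad\text{for }|Z|=1
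\]
on $\Sing$, and hence on a neighborhood $\mathcal O$ of $\Sing$.

After shrinking $\mathcal O$, we have $\inf_yJ(t,y,x')\ge a(x')|t|/(1+\eps)$ at its points with $t<0$. Indeed, for small $y$ this follows from $J_*\ge0$ and the continuity of $J_t$, and for other $y$ we have $J\gtrsim1$. So if $(t,\yb,x')\in\mathcal O$, then \eqref{eq:slope} gives $am\le(1+\eps)/|t|$ for $t<0$. We use this when $t\le-\rho^{2n}$, and we use $m\lesssim1/W$ at later times. In both cases,
\[
am\le\frac{1+\eps}W+C\omega.
\]
If $(t,\yb,x')\notin\mathcal O$, then $\delta\gtrsim1$ and $m\lesssim1\lesssim\omega$. The lemma follows on renaming $\eps$.
\end{proof}

\subsection{The estimate for all derivatives}

\begin{proof}[Proof of Lemma~\ref{lem:coarse}]
Fix $k$, let $|\alpha|=k$, and put $Z:=D^\alpha z$. Write $\mathcal G:=\sum_{|\gamma|=k}|\nabla D^\gamma z^{\II}|$. Applying $D^\alpha$ to \eqref{eq:linear}, we obtain
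\begin{equation}\label{eq:commuted}
\Lin Z+\alpha_1(\p_1\tA_1)Z+\frac{c_\alpha\mathbf 1_{t<0}}WZ=D^\alpha G+\mathcal R.
\end{equation}
The constant $c_\alpha=(1+\frac1{2n})(\alpha_0+\alpha_1)+\frac34|\alpha'|\ge\alpha_1$ comes from differentiating the weight in $D^\alpha$. We claim that
\begin{equation}\label{eq:commutator}
|\mathcal R|\lesssim\omega|D^{\le k}z|+W^{-1}|D^{\le k-1}z|+\frac\nu W\mathcal G.
\end{equation}
This follows from the Leibniz rule, \eqref{eq:small}, and \eqref{eq:coeffs}. Suppose $D^\gamma$ falls on a coefficient, with $|\gamma|\ge1$.
\begin{itemize}
\item In $\tA_1\p_1$, the case $\gamma=\iota_1$ is displayed in \eqref{eq:commuted}. The cases $\gamma=\iota_0$ and $\gamma=\iota_j$ with $j\ge2$ contribute $r/W$ and $W^{-3/4}$ times $|D^{\le k}z|$. If $|\gamma|\ge2$, we get $W^{-1}|D^{\le k-1}z|$.
\item In $\tA_j\p_j$ with $j\ge2$, we get $rW^{-3/4}|D^{\le k}z|$. In $\CC$, we get $W^{-1}|D^{\le k-1}z|$.
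\item In the second-order term, we get $\nu r\ell^{-1}\mathcal G=\nu W^{-1}\mathcal G$ if $|\gamma|=1$. If $|\gamma|\ge2$, we get $\nu(\ell W)^{-1}|D^{\le k}z|$, and the same holds for $\nu\PP_j\p_j$.
\end{itemize}

Now pair \eqref{eq:commuted} with $SZ$ and integrate by parts over $\Omega$. The terms $\p_tS$ and $\p_jA_j$ with $j\ge2$ are $O(\omega)$. Since $S\PP_j$ has rows only in block $\II$, we can move the derivative in $\nu SZ\cdot\PP_j\p_jZ$ off the second factor and onto $S\PP_j$ and $Z^{\II}$. The lower-order viscous terms are then bounded by
\[
C\nu W^{-1}|\nabla Z^{\II}||Z|+C\nu(\ell W)^{-1}|Z|^2.
\]
Using \ref{H2}, \eqref{eq:small}, and Young's inequality, we find
\begin{multline}\label{eq:energy}
\frac12\frac d{dt}\int SZ\cdot Z+c\nu\int|\nabla Z^{\II}|^2\\
\le\int\Big[\qq_{\alpha_1}(Z)-\frac{\alpha_1}WSZ\cdot Z+C\omega|Z|^2+SZ\cdot(D^\alpha G+\mathcal R)\Big].
\end{multline}
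For $t>0$, we have paid for the second term on the right with the third.

If $\alpha_1=0$, we use $\qq_0(Z)\le C_0W^{-1}SZ\cdot Z$, where $C_0$ does not depend on $k$. If $\alpha_1\ge1$, Lemma~\ref{lem:form} with $\eps=\frac12$ gives
\[
\qq_{\alpha_1}(Z)-\frac{\alpha_1}WSZ\cdot Z\le\Big(\frac1W+C\omega\Big)SZ\cdot Z+\frac CW|\tA_1Z|^2.
\]
We control the last term through the equation. Applying $\ell D^{\alpha-\iota_1}$ to \eqref{eq:linear} and using \eqref{eq:coeffs}, we obtain
\[
|\tA_1Z|\lesssim|D^{\alpha-\iota_1+\iota_0}z|+r|D^{\le k}z|+\nu\mathcal G+\ell|D^{\le k}G|.
\]
Consequently,
\begin{equation}\label{eq:trade}
\frac1W|\tA_1Z|^2\lesssim\frac1W|D^{\alpha-\iota_1+\iota_0}z|^2+\omega|D^{\le k}z|^2+\rho^2\nu\mathcal G^2+W|D^{\le k}G|^2.
\end{equation}
The first term on the right has one fewer derivative in $x_1$. We therefore sum \eqref{eq:energy} with small weights, setting
\[
E_k:=\sum_{|\alpha|=k}\theta^{\alpha_1}\int SD^\alpha z\cdot D^\alpha z.
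\]
If $\theta=\theta(k)>0$ is small, the first term in \eqref{eq:trade} contributes at most $E_k/W$ to the sum. For small $\nu$, the dissipation absorbs the term $\rho^2\nu\mathcal G^2$. It also absorbs the last term in \eqref{eq:commutator}, at the cost of $C\omega|Z|^2$. The pairings of $SZ$ with $D^\alpha G$ and with the second term in \eqref{eq:commutator} are each at most $W^{-1}SZ\cdot Z$, plus multiples of $W|D^\alpha G|^2$ and $W^{-1}|D^{\le k-1}z|^2$. With $N_0:=C_0+4$, we conclude that
\[
E_k'\le\Big(\frac{2N_0}W+C\omega\Big)E_k+CW\|G\|_k^2+CW^{-1}\|z\|_{k-1}^2,
\]
where the last term is absent for $k=0$. Here $C$ depends on $k$, but $N_0$ does not.

At $t=t_0$, the equation expresses the time derivatives of $z$ through derivatives of $G$, so $E_k(t_0)\lesssim1$. By \eqref{eq:Gronwall} and induction on $k$, we have $E_k\lesssim W^{-2p}$.
\end{proof}

\subsection{The estimate on lines}

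\begin{proof}[Proof of Lemma~\ref{lem:line}]
Fix $x'$ and $\eps>0$, and take $C_*$ from Lemma~\ref{lem:form} with $i=0$. Define
\[
M:=S-4C_*\varphi A_1,\qquad\varphi:=\sigma\arctan(\yb/\sigma).
\]
Both $M$ and $M\tA_1$ are symmetric, and $M=S+O(\sigma)$. So there is $t_1<0$, independent of $\nu$, such that $M\ge S/2$ for $t\ge t_1$. For $t\le t_1$, we have $W\gtrsim1$ and there is nothing to prove. For $t\ge t_1$, let $E:=\int_\R Mz\cdot z\,dx_1$.

Pair \eqref{eq:linear} with $Mz$ and integrate in $x_1$ alone. Since $\p_tM=O(\sigma/W)$, the terms $\p_t+\tA_1\p_1+\CC$ contribute to $\frac12E'$ the integral of
\[
\qq_0(z)-2C_*(\p_1\varphi)\,S\tA_1z\cdot\tA_1z+O(\omega)|z|^2.
\]
Where $|\yb|\le\sigma$, we have $\p_1\varphi\ge m/2$. Elsewhere $\p_1\varphi\ge0$ and $m\lesssim\sigma^{-2n}=W^{-1/2}\lesssim\omega$. By Lemma~\ref{lem:form}, this contribution is at most $[(\frac12+\eps)W^{-1}+C\omega]E$.

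Next consider $\nu Mz\cdot\tB_{11}\p_1^2z$. Replacing $M$ by $S$ costs $C\sigma\nu\ell^{-2}[z]_2\sqrt E$, and $\nu\ell^{-2}\le W^{-1}$. After this replacement, integration by parts leaves a nonpositive term and an error $C\nu(\ell W)^{-1}[z]_1\sqrt E$. The terms $\nu\PP_j\p_jz$ obey the same bound as this error. Every remaining term of $\Lin z$ contains a derivative in $x'$, and is $O(W^{-3/4})|D^{\le2}z|$. By \eqref{eq:small},
\[
\frac12E'\le\Big(\frac{\frac12+\eps}W+C\omega\Big)E+C\Big(\frac\sigma W[z]_2+[G]_0\Big)\sqrt E.
\]
By hypothesis, the last bracket is $O(W^{-p'-2\eps-1})$. Applying \eqref{eq:Gronwall} to $\sqrt E$ from time $t_1$, we obtain $\sqrt E\lesssim W^{-p'-2\eps}$, uniformly in $x'$.
\end{proof}

\section{The approximate solution}\label{sec:approx}

Set $u_{[0]}:=w$, and define recursively
\begin{equation}\label{eq:correctors}
\Lin z_{K+1}=-\NL(u_{[K]}),\qquad z_{K+1}(t_0,\cdot)=0,\qquad u_{[K+1]}:=u_{[K]}+z_{K+1}.
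\end{equation}
Every step uses the same operator $\Lin$, whose coefficients are explicit. We can now state the main result.

\begin{theorem}\label{thm:main}
Assume \ref{H1}--\ref{H5}. Fix $\Lambda\ge0$, $K\ge0$, $\eps>0$, and a spatial multi-index $\alpha$. There are $\nu_0,C>0$ such that for $\nu\in(0,\nu_0]$, the solution $u^\nu$ of \eqref{eq:main} with data $u^0(t_0,\cdot)$ exists classically on $I\times\Omega$, and
\[
\|\p_x^\alpha(u^\nu-u_{[K]})\|_{L^\infty(I\times\Omega)}\le C\rho^{(K+3)/2-(2n+1)|\alpha|-\eps}.
\]
\end{theorem}

Theorem~\ref{thm:rough} follows, because $|w-\hat u|\lesssim\nu\delta^{-2n}\le\rho^2$. We deduce the corollaries before turning to the proof.

\begin{proof}[Proof of Corollary~\ref{cor:profile}]
By \ref{H4}, $J_*(\cdot,x')$ vanishes to order exactly $2n$ at $y=0$. Put $y=\rho\eta$. Taylor's theorem gives $\rho^{-2n}J\to b\eta^{2n}-a\tau$, and hence
\[
\frac\Phi\nu\to\kappa\Big(\frac{b\eta^{2n+2}}{(2n+1)(2n+2)}-\frac{a\tau\eta^2}2-\xi\eta\Big)
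\]
locally uniformly. By Lemma~\ref{lem:inviscid}, $\Phi/\nu\ge c\eta^2-C$ for bounded $(\tau,\xi)$. Dominated convergence then gives $\yb/\rho\to\mathcal U$ locally uniformly. Since $\hat u=U(0,0,x')+\yb e+O(\rho^2)$, Theorem~\ref{thm:rough} completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rate}]
For $t\le0$, we have $u^0=U(t,y_0,x')$. By Lemma~\ref{lem:Laplace}(i), $|\hat u-u^0|\lesssim\nu\delta^{-2n-1}\le\rho$. Together with Theorem~\ref{thm:rough}, this gives the upper bound.

For the lower bound, take $x'\in\Sing$, $t=0$, and $x_1=\rho^{2n+1}\xi$. Then
\[
\rho^{-1}\big[u^0-U(0,0,x')\big]\to\big[(2n+1)\xi/b\big]^{1/(2n+1)}e.
\]
This limit is not smooth at $\xi=0$, whereas $\mathcal U(0,\cdot)$ is smooth. So it differs from $\mathcal U(0,\xi)e$ at some $\xi$, and Corollary~\ref{cor:profile} gives the lower bound.
\end{proof}

\subsection{Forcing estimates}
If $z\in\nu\XX^{1/2}$, then the Sobolev inequality in $x_1$ gives
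\begin{equation}\label{eq:sup}
\|D^\alpha z\|_{L^\infty(\Omega)}\lesssim\ell^{-1/2}[z]_{|\alpha|+1}\lesssim\nu W^{-1-\frac1{4n}-\eps}\le\min\{\rho^{3/2},\rho^{1/2}r\}\,W^{-\eps}.
\end{equation}
In the last step, we used $\nu W^{-1-1/(4n)}=\rho^{2n+2}r^{-2n-1/2}$ and $r\ge\rho$.

\begin{lemma}\label{lem:correctors}
For every $K\ge0$, we have $\NL(u_{[K]})\in\nu\rho^{K/2}\XX^{3/2}$ and $z_{K+1}\in\nu\rho^{K/2}\XX^{1/2}$.
\end{lemma}

\begin{proof}
The second claim follows from the first by Proposition~\ref{prop:linear}. We prove the first by induction.

By Proposition~\ref{prop:w}, $|D^\alpha\NL(w)|\lesssim\nu\delta^{-4n}$, and $\NL(w)$ is supported in a fixed compact set. On that set, \eqref{eq:delta-x} gives
\[
\int\delta^{-8n}\,dx_1\le W^{-3}\int\delta^{-2n}\,dx_1\lesssim W^{-3}.
\]
Thus $\NL(w)\in\nu\XX^{3/2}$.

Suppose the lemma holds up to $K$. By \eqref{eq:correctors},
\[
\NL(u_{[K+1]})=\int_0^1\big[\NL'(u_\theta)-\NL'(w)\big]z_{K+1}\,d\theta,\qquad u_\theta:=u_{[K]}+\theta z_{K+1}.
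\]
Here $u_\theta-w\in\nu\XX^{1/2}$, so $|D^\alpha(u_\theta-w)|\lesssim\rho^{1/2}rW^{-\eps}$ by \eqref{eq:sup}. In particular, $u_\theta$ stays in a compact subset of $\mathcal V$. Write the second-order operator $\NL'(u_\theta)-\NL'(w)$ in terms of scaled derivatives. Each coefficient contains a factor $D^\gamma(u_\theta-w)$, multiplied by $O(\ell^{-1})$ in the inviscid terms and by $O(\nu\ell^{-2})$ in the viscous terms. Since $\nu\lesssim\ell$ and $r/\ell=1/W$, the coefficients and all their scaled derivatives are $O(\rho^{1/2}W^{-1-\eps})$. So this operator maps $\XX^{1/2}$ into $\rho^{1/2}\XX^{3/2}$, which closes the induction.
\end{proof}

\subsection{Energy estimates}
We use Kawashima's local existence theorem \cite[Theorem~2.9]{Kaw}. Under \ref{H1} and \ref{H2}, let $s>d/2+2$ be an integer, and take data in $\bar u+H^s$ with values in a compact subset of $\mathcal V$. Then \eqref{eq:main} has a unique solution in $\bar u+C_tH^s$, for a time that depends only on $\nu$, the $H^s$ norm, and the compact set. The proof is the same on $\R^d$ and on the cylinder.

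\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an integer $s>d/2+2+|\alpha|$, and let $K'>K$ be large. Write $u_*:=u_{[K']}$ and $v:=u^\nu-u_*$. We undo the flattening and stretch space and time by the factor $\nu^{-1}$, so that the viscosity becomes $1$. Below, derivatives and Sobolev norms refer to the stretched variables.

By \eqref{eq:coeffs}, \eqref{eq:sup}, and $\nu\lesssim\ell$, the first time derivative of $u_*$ and its spatial derivatives of orders $1$ to $s+2$ are bounded by $C_s\nu/W$. The correctors contribute only $o(\nu/W)$ to these bounds. So $C_s$ is independent of $K'$, provided $\nu$ is small in terms of $K'$. By Lemma~\ref{lem:correctors}, the residual $\mathcal E:=\nu\NL(u_*)$ satisfies
\[
\|\mathcal E\|_{H^s}\lesssim_{K'}\nu^{-C}\rho^{K'/2},
\]
with $C$ independent of $K'$. The difference $v$ vanishes initially and solves
\[
\p_tv+\tA_j(u^\nu)\p_jv-\tB_{jk}(u^\nu)\p_j\p_kv=\mathcal R_1+\mathcal R_2-\mathcal E,
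\]
where
\begin{align*}
\mathcal R_1&:=-\big[\tA_j(u^\nu)-\tA_j(u_*)\big]\p_ju_*+\big[\tB_{jk}(u^\nu)-\tB_{jk}(u_*)\big]\p_j\p_ku_*,\\
\mathcal R_2&:=\tilde Q(u^\nu,\nabla u^\nu)-\tilde Q(u_*,\nabla u_*).
\end{align*}

Work on a time interval on which $\|v\|_{H^s}\le\nu$. If $K'$ is large, then $|\p_tu^\nu|+|\nabla u^\nu|\le C_s\nu/W$ there. Since $Q$ is quadratic in the gradient, the Moser inequalities give
\[
\|\mathcal R_1\|_{H^s}+\|\mathcal R_2\|_{H^{s-1}}+\|[\p^\gamma,\tA_j(u^\nu)]\p_jv\|_{L^2}\le C_s\frac\nu W\|v\|_{H^s}
\]
and
\[
\|[\p^\gamma,\tB_{jk}(u^\nu)]\p_j\p_kv\|_{L^2}\le C_s\frac\nu W\|\nabla v^{\II}\|_{H^s}
\]
for spatial multi-indices $|\gamma|\le s$. Let $E:=\sum_{|\gamma|\le s}\int S(u^\nu)\p^\gamma v\cdot\p^\gamma v$. The term $\mathcal R_2$ has components only in block $\II$, so at top order we can move one of its derivatives onto $v^{\II}$. The dissipation then absorbs each factor $\|\nabla v^{\II}\|_{H^s}$, and we obtain
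\[
E'\le C_s\frac\nu WE+C_s\|\mathcal E\|_{H^s}\sqrt E.
\]
The stretched time interval has length $O(\nu^{-1})$, and the integral of $\nu/W$ over it is $\int_IW^{-1}\,dt\lesssim\log(1/\nu)$. By Gr\"onwall's inequality,
\[
\|v\|_{H^s}\lesssim_{K'}\nu^{-C'}\rho^{K'/2},
\]
with $C'$ independent of $K'$. For large $K'$ and small $\nu$, this improves the assumption $\|v\|_{H^s}\le\nu$. By continuity and local existence, $u^\nu$ exists on all of $I$ and the bound holds throughout.

Return to the original variables. For large $K'$, the Sobolev inequality makes $\p_x^\alpha v$ smaller than any prescribed power of $\nu$. Finally,
\[
u^\nu-u_{[K]}=v+z_{K+1}+\dots+z_{K'}.
\]
By Lemma~\ref{lem:correctors} and \eqref{eq:sup}, these correctors and their scaled derivatives are $O(\rho^{(K+3)/2-\eps})$. Each spatial derivative costs at most $C\ell^{-1}\le C\rho^{-2n-1}$, and the theorem follows.
\end{proof}

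\appendix
\section{Examples of shock formation}\label{sec:examples}

We show that \ref{H3}--\ref{H5} hold for solutions that blow up at a single point, in any dimension. The idea of solving for $(X,U)$ by the Cauchy--Kovalevskaya theorem comes from Alinhac's theory of geometric blowup \cite{Ali}. In this appendix we use the original coordinates.

\begin{proposition}
Assume \ref{H1}, and suppose that $S$ and $A_j$ are analytic near $\bar u$. Suppose that $S^{-1}A_1$ has a simple, genuinely nonlinear eigenvalue $\lambda$ at $\bar u$, whose eigenvector has a nonzero component in block $\II$. Then for each $n\ge1$, there is an inviscid solution satisfying \ref{H3}--\ref{H5} for which $\Sing$ is a single point.
\end{proposition}

In particular, this applies to sound waves in an ideal gas.

\begin{proof}
Let $R(y)$ be the integral curve of the eigenvector through $R(0)=\bar u$, parametrized so that $\lambda(R(y))=\lambda_0-y$. Put $e:=R'(0)$. We seek $X$ and $U=R(y)+Y$, with $Y\cdot e=0$, as functions of $(t,y,\zeta)$. Here $\zeta=\varsigma x'$ for a small parameter $\varsigma$. Equation \eqref{eq:hodo} becomes
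\begin{equation}\label{eq:CK}
\Big(A_1-X_tS-\varsigma\sum_{j\ge2}X_{\zeta_j}A_j\Big)U_y+X_y\Big(SU_t+\varsigma\sum_{j\ge2}A_jU_{\zeta_j}\Big)=0.
\end{equation}
For $\varsigma=0$, this is solved by $Y=0$ and
\[
X^\flat:=y^{2n+1}+y|\zeta|^{2n}+t(\lambda_0-y).
\]
For general $\varsigma$, we prescribe $(X,Y)=(X^\flat,0)$ on the hypersurface $\{t=y\}$.

Vary the derivatives of $(X,Y)$ across this hypersurface by $(p,q)\in\R\times e^\perp$. At the origin, the left side of \eqref{eq:CK} changes to first order by $-pSe-(A_1-\lambda_0S)q$. This map is invertible, because $A_1-\lambda_0S$ maps $e^\perp$ onto itself and $Se\cdot e>0$. So we can solve \eqref{eq:CK} for the transversal derivatives. The Cauchy--Kovalevskaya theorem gives a solution near the origin that is analytic in $(t,y,\zeta,\varsigma)$ and equals $(X^\flat,0)$ at $\varsigma=0$.

The pair $(X^\flat,0)$ solves \eqref{eq:CK} up to $O(|(y,\zeta)|^{2n})$. By the recursion for the Taylor coefficients, $X-X^\flat$ and $Y$ therefore vanish to order $2n+1$ at $(t,y,\zeta)=0$. Hence
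\[
J=(2n+1)y^{2n}+|\zeta|^{2n}-t+O\big(\varsigma|(t,y,\zeta)|^{2n}\big).
\]
Fix a small $\varsigma>0$. Then $J\asymp|t|+|(y,x')|^{2n}$ near the origin for $t\le0$, and $|\p^\gamma J_*|\lesssim J_*^{1-|\gamma|/(2n)}$ for spatial derivatives of order $|\gamma|<2n$. This gives \ref{H4} locally. At the origin, $J_t=-1$, $U_y=e$, and the matrix in \ref{H5} is $A_1-\lambda_0S$. So \ref{H5} holds.

It remains to make the solution global in space. For small $L>0$ and all small $|t_0|$, the pair $(X,U)$ defines a solution $u^{\mathrm{loc}}$ on $[t_0,0]\times\{|x|<4L\}$ that is smooth away from the origin. Choose data at time $t_0$ that agree with $u^{\mathrm{loc}}$ on $\{L\le|x|\le3L\}$ and equal $\bar u$ near $x=0$ and on $\{|x|\ge4L\}$. Using fixed cutoffs, we can bound these data in every $C^k$ uniformly as $t_0\to0$. For small $|t_0|$, they therefore generate a smooth solution on $[t_0,0]$. By finite speed of propagation, this solution is constant for large $x$ and agrees with $u^{\mathrm{loc}}$ near $|x|=2L$. Gluing the two there defines $u^0$.

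Finally, take a cutoff $0\le\chi(y,x')\le1$ with small support that equals $1$ near the origin. Replace $X$ by
\[
\chi(0,x')X(t,0,x')+\int_0^y\big(\chi J+1-\chi\big)\,dy',
\]
and define $U:=u^0(t,X,x')$. Nothing changes near the origin, and $u^0$ is smooth elsewhere. So \ref{H3}--\ref{H5} hold globally.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} L.~Abbrescia and J.~Speck, \emph{The emergence of the singular boundary from the crease in $3D$ compressible Euler flow}, arXiv:2207.07107.
\bibitem{Ali} S.~Alinhac, \emph{Blowup for nonlinear hyperbolic equations}, Birkh\"auser, Boston, 1995.
\bibitem{ACG1} J.~Anderson, S.~Chaturvedi, and C.~Graham, \emph{Shock formation in 1D conservation laws I: Inviscid structure}, arXiv:2506.17148.
\bibitem{ACG2} J.~Anderson, S.~Chaturvedi, and C.~Graham, \emph{Shock formation in 1D conservation laws II: Vanishing viscosity}, arXiv:2506.17156.
\bibitem{BCS} A.~Bressan, L.~Caravenna, and W.~Shen, \emph{Local asymptotic patterns for viscous approximations of conservation laws}, arXiv:2605.00189.
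\bibitem{CG} S.~Chaturvedi and C.~Graham, \emph{The inviscid limit of viscous Burgers at nondegenerate shock formation}, Ann. PDE \textbf{9} (2023); arXiv:2204.01170.
\bibitem{Chr} D.~Christodoulou, \emph{The formation of shocks in 3-dimensional fluids}, European Mathematical Society, Z\"urich, 2007.
\bibitem{Good} J.~Goodman, \emph{Nonlinear asymptotic stability of viscous shock profiles for conservation laws}, Arch. Rational Mech. Anal. \textbf{95} (1986), 325--344.
\bibitem{GX} J.~Goodman and Z.~Xin, \emph{Viscous limits for piecewise smooth solutions to systems of conservation laws}, Arch. Rational Mech. Anal. \textbf{121} (1992), 235--265.
\bibitem{GMWZ} O.~Gu\`es, G.~M\'etivier, M.~Williams, and K.~Zumbrun, \emph{Navier--Stokes regularization of multidimensional Euler shocks}, Ann. Sci. \'Ecole Norm. Sup. \textbf{39} (2006), 75--175.
\bibitem{Hopf} E.~Hopf, \emph{The partial differential equation $u_t+uu_x=\mu u_{xx}$}, Comm. Pure Appl. Math. \textbf{3} (1950), 201--230.
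\bibitem{Ilin} A.~M. Il'in, \emph{The Cauchy problem for a quasilinear parabolic equation with a small parameter}, Dokl. Akad. Nauk SSSR \textbf{283} (1985), 530--534. See also \emph{Matching of asymptotic expansions of solutions of boundary value problems}, Amer. Math. Soc., 1992.
\bibitem{Kaw} S.~Kawashima, \emph{Systems of a hyperbolic--parabolic composite type, with applications to the equations of magnetohydrodynamics}, doctoral thesis, Kyoto University, 1983.
\bibitem{LS} J.~Luk and J.~Speck, \emph{Shock formation in solutions to the 2D compressible Euler equations in the presence of non-zero vorticity}, Invent. Math. \textbf{214} (2018), 1--169.
\bibitem{SV} S.~Shkoller and V.~Vicol, \emph{The geometry of maximal development and shock formation for the Euler equations in multiple space dimensions}, arXiv:2310.08564.
\bibitem{WYZ} C.~Wang, Y.~Yang, and Z.~Zhang, \emph{The inviscid limit of viscous Burgers through shock formation and development}, arXiv:2610.16420.
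\bibitem{Zak} S.~V. Zakharov, \emph{Singularities of $A$ and $B$ types in asymptotic analysis of solutions of a parabolic equation}, Funct. Anal. Appl. \textbf{49} (2015), 307--310.
\end{thebibliography}

\end{document}
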